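# Cusp formation in the stable regime for the Muskat problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth periodic solutions of the two-phase Muskat problem in the plane that form a cusp in finite time. The interface is a graph, with the heavy fluid below, up to and including the singular time. There are no walls and no forcing. We determine the blow-up profile and obtain infinitely many blow-up rates for the curvature.

## 1. Introduction

Two fluids of equal viscosity fill a porous plane, with density $1$ below the graph $y=f(x,t)$ and $-1$ above it. For $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$, Darcy's law gives the Muskat equation

$$f_t(x)=\frac1{2\pi}\int_{\mathbb T}\frac{\sin(x-x')\,(f_x(x)-f_x(x'))}{\cosh(f(x)-f(x'))-\cos(x-x')}\,dx'. \tag{1}$$

This is the Rayleigh–Taylor *stable regime*.

**Previous results.** The problem is locally well posed [8], even in critical spaces [1, 2]. Solutions stay smooth while the slope stays bounded and uniformly continuous [7]. They are global if the initial slope is less than 1 [3].

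Castro, Córdoba, Fefferman, Gancedo and López-Fernández [6] showed that a graph can turn over while remaining an analytic curve. Castro, Córdoba, Fefferman and Gancedo [4] then found a solution that turns over and later ceases to be $C^4$. That breakdown occurs in the unstable regime, and the curve remains $C^3$.

Zlatoš [15] proved that stable-regime singularities occur on the half-plane when the interface touches the bottom. He pointed out that their existence on the whole plane is open. The known splash singularities [5] concern the one-phase problem, and the recent blow-up results [9, 14] concern smooth densities rather than interfaces.

**The result.** For $A>0$ define an even analytic function $\mathsf C_A$ by
$$\mathsf C_A(r^3+Ar)=-r^2-\tfrac23A .$$
For $|x|\gg A^{3/2}$ it has a convergent expansion
$$\mathsf C_A(x)=-|x|^{2/3}-\tfrac19A^2|x|^{-2/3}+O(A^3|x|^{-4/3}). \tag{2}$$
Fix $x_0\in(0,1]$ and any even function $f_*$ on $\mathbb T$, smooth away from $0$, with $f_*(x)=f_*(0)-|x|^{2/3}$ for $|x|\le x_0$.

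**Theorem.** *Let $n$ be a sufficiently large even integer. There are $T,b,\beta>0$ and an even solution $f\in C^\infty(\mathbb T\times[-T,0))$ of (1) with the following properties. Write $\tau=-t$.*

1. *The fluid velocity is bounded, and $|f_x|\le C\min(|x|^{-1/3},\tau^{-n})$ for $|x|\le\pi$.*
2. *As $t\to0$, $f(\cdot,t)$ converges uniformly, and in $C^n$ away from $x=0$. The limit has a cusp:*
$$f(x,0)-f(0,0)=-b|x|^{2/3}(1+o(1))\qquad(x\to0).$$
3. *The curvature at the tip blows up: $\tau^{4n}f_{xx}(0,t)\to-2b/\beta^2$. Moreover,*
$$\tau^{-2n}\big(f(\tau^{3n}\xi,t)-f(0,t)\big)\to b\big(\mathsf C_\beta(\xi)-\mathsf C_\beta(0)\big)\quad\text{in }C^1_{loc}(\mathbb R).$$

*The solution can be chosen arbitrarily close to $f_*$ in $L^\infty_tH^1_x$.*

Thus the interface itself can become singular in the whole plane without turning over, and it loses even $C^1$ regularity. Since solutions are instantly analytic [6], the initial datum can be taken analytic.

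The slope becomes infinite at the cusp. The sharper form of the question in [15], whether a singularity can form with bounded slope, is not settled here. Our data are tuned by finitely many parameters, and we do not claim that the blow-up is stable.

**Idea of the proof.** A thin spike whose shape changes slowly must be close to a cubic $B\,\mathsf C_A$ (Lemma 4). By (2), the quantity $\phi=BA^2$ can be read off *linearly* from $f$ away from the tip. An energy estimate that is uniform in the sharpness of the spike then shows that $\phi$ is close to a polynomial in time. We choose the data so that this polynomial vanishes to order $4n$ at $t=0$.

These cubics are familiar from ill-posed one-phase Hele-Shaw flow [12]. Finite-dimensional shooting and high-order energies are standard in type II blow-up [11, 13]. Rellich identities were used for the one-phase Muskat problem in [10].

## 2. Notation

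All interfaces are even. Write $z=x+iy$ and $\gamma(x)=x+if(x)$. Let $\Gamma$ be the graph and $D$ the region below it. Boundary values are taken from $D$. Set
$$G(z)=\tfrac1\pi\log|2\sin\tfrac z2|,\qquad \mathcal Sw(z)=\int_{\mathbb T}G(z-\gamma(x'))\,w(x')\,dx'.$$
The upward normal derivative of $\mathcal Sw$ jumps across $\Gamma$ by $2w/|\gamma'|$. The pressure is $p=\mathcal S1$ and the stream function is $\psi=-\mathcal Sf_x$. The velocity in $D$ is $u=(-\psi_y,\psi_x)=-\nabla p-(0,1)$.

Equation (1) reads $f_t=u_2-u_1f_x=\partial_x\Psi[f]$, where
$$\Psi[f]=\psi\circ\gamma=\int_{\mathbb T}\mathsf k\big(x-x',f(x)-f(x')\big)dx',\qquad \mathsf k(x,y)=\tfrac1\pi\arctan\big(\tanh\tfrac y2\cot\tfrac x2\big).$$
Since $\partial_y\mathsf k=\partial_xG$, the linearization of $\Psi$ is
$$T_fw=w\,\partial_x\mathcal S1-\partial_x\mathcal Sw=-u_1w-\partial_x\mathcal Sw\quad\text{on }\Gamma. \tag{3}$$

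**Weights.** Put $N=4n$, $M=9n/2$ and $\kappa=10^{-3}$. Let $\varepsilon$ be small and $0<\tau\le3\varepsilon$. For $|x|\le\pi$ define
$$a=\varepsilon\tau^n,\quad d=a^4+|x|,\quad \ell=a+|x|^{1/3},\quad s=d/\ell^4,\quad R=sd,\quad \theta=d^{1/(3n)}.$$
Here $a^4$ will be the radius of the tip, $s$ the size of the slope, $R$ the distance to the tip, and $\theta$ the local time scale. Implicit constants never depend on $\varepsilon$ or $t$. We have
$$1\lesssim s\lesssim\ell^{-1},\qquad \ell^4\lesssim d\lesssim\ell^3,\qquad \ell\approx a+\sqrt R,\qquad sR\lesssim d^{1/3},\qquad\theta^M=d^{3/2}.$$
At two points with $d\le d'$ we have $R/R'\lesssim(d/d')^{2/3}$ and $s/s'\lesssim(d'/d)^{1/3}$.

Let $\mathsf L=\log(10/d)$ and $\varpi=\theta^{-\kappa/4}$. Every power of $\mathsf L$ is $\lesssim\varpi$.

A smooth even $f$ is a *spike of order $m$ with constant $C$* if
$$|\partial_t^j\partial_x^lf_x|\le Cs\,\theta^{-j}d^{-l}\quad(j+l\le m), \tag{S1}$$
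$$-f_x\ge s/C\quad(a^4\le x\le x_0). \tag{S2}$$
For a spike, $|\gamma'|\approx s$ and $a^4+|\gamma(x)-\gamma(0)|\approx R$. Also $|\gamma(x)-\gamma(x')|\approx\int_x^{x'}s$ for $0\le x\le x'\le\pi$.

**Lemma 1.** *Suppose $B\approx1$, $\phi\approx a^4$, $|\partial_t^jB|\lesssim1$ and $|\partial_t^j\phi|\lesssim\min(1,a^4\tau^{-j})$ for $j\le M+1$. Let $A=\sqrt{\phi/B}$. Then $B\,\mathsf C_A$ satisfies (S2), and it satisfies (S1) for $j\le M+1$ and each $l$.*

*Proof.* We have $\mathsf C_A'=-2r/(3r^2+A)\approx-x/\ell^4$. For $|x|\lesssim a^3$, use the scaling $\mathsf C_A(x)=A\,\mathsf C_1(A^{-3/2}x)$ and $\theta\lesssim\tau$.

For $|x|\gg a^3$, use (2). The hypotheses give $|\partial_t^j\phi|\lesssim\ell^4\theta^{-j}$, which handles the second term. The $j$-th time derivative of the remainder has relative size $\tau^{-j}(a/\ell)^6$. This is $\lesssim\theta^{-j}$ because $j\le6n$. ∎

**Blocks.** At each time, choose $i_0$ with $2^{-i_0}x_0\in(4a^4,8a^4]$. Cover $[0,\pi]$ by the following *blocks*:

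- the central block $|x|\le2^{-i_0}x_0$;
- the dyadic blocks $[2^{-i-1}x_0,2^{-i+1}x_0]$ for $3\le i\le i_0$;
- the outer block $[x_0/8,2\pi-x_0/8]$.

Let $I^*$ be a slight enlargement of a block $I$. On $I^*$ we freeze the weights and write
$$\xi=x/d,\qquad F=f/R,\qquad\partial^\alpha=(\theta\partial_t)^j\partial_\xi^l\quad\text{for }\alpha=(j,l).$$
With $\|\cdot\|_I$ denoting the $L^2(I,d\xi)$ norm, set
$$N_k(I)=\sum_{|\alpha|<k}\|\partial^\alpha F_\xi\|_I+\inf_{c\in\mathbb R}\|(\theta\partial_t)^kF-c\|_I,\qquad P(I)=\sum_{|\alpha|<M}\|\partial^\alpha F_\xi\|_I,$$
$$N^*(I)=1+\sum_{I'}\min(d/d',d'/d)^{1/7}N_{M-1}(I').$$
Norms written $\|\cdot\|_{L^2}$ use $dx$ unless another variable is indicated.

Call $(j,l)$ *good* if $j\le M$ and either $l\ge2$ or $j\ge M-1$. Every index of length $M$ is good.

## 3. Estimates for the flux

**Lemma 2.** *Let $f$ be a spike of order $M/2$, let $W=\partial_t^Mf$, and let $\mu>0$.*

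*(a) The function $g=\partial_t^M\Psi-T_fW$ satisfies*
$$\|sg\|_{L^2(I)}\le\mu\varpi P(I^*)+C_\mu\varpi N^*(I).$$

*(b) Suppose $f_t=\partial_x(\Psi+E)$, with $\frac sd|\partial^\alpha E|\lesssim\mathsf L$ for $|\alpha|=M$. Then*
$$P(I)\le\mu P(I^*)+C_\mu\big(\varpi N^*(I)+d^{1/4}\|\ell W\|_{L^2(I^*)}\big).$$

*(c) If $\alpha$ is good and (S1) holds for all indices $\le\alpha$, then $\frac sd|\partial^\alpha\Psi|\lesssim\mathsf L$.*

*(d) Suppose $v$ is even, vanishes for $|x|\le a^3$, and $|\partial_x^lv|\lesssim R\ell^{4/5}d^{-l}$ for $l\le4$. Then $|\partial_x^lT_fv|\lesssim s\,d^{2-l}\ell^{-1/4}$ for $l=2,3$.*

*Proof.* By evenness, $\Psi=\int_0^\pi K\,dx'$, where
$$K=\mathsf k(x-x',\delta)+\mathsf k(x+x',\delta),\qquad\delta=f(x)-f(x').$$
Split the integral with a time-independent cutoff $\chi(x')$ that is supported in $I^*$ and equals 1 on a neighbourhood $\hat I$ of $I$.

**The far part.** Let $x'$ lie in a block $I'$, and put $\bar R=\max(R,R')$. Then $|\gamma(x)-\gamma(x')|\gtrsim\bar R$. Since $\partial_\delta K$ is odd in $x$,
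$$|(d\partial_x)^i\partial_\delta^mK|\lesssim\bar R^{-m}(d/\bar R)^{\max(i,1)}\qquad(i+m\ge1). \tag{4}$$
For good $\alpha$, the contribution of $I'$ to $\frac sd\partial^\alpha\Psi$ is therefore bounded by averages over $I'$ of terms
$$\frac{s\,d'}{\bar R}\Big(\frac d{\bar R}\Big)^{(i-1)_+}\prod_\nu\frac{|\partial^{\alpha_\nu}\delta|}{\bar R},\qquad (0,i)+\sum\alpha_\nu=\alpha .$$
A factor containing a space derivative equals $(R/\bar R)|\partial^{\alpha_\nu}F|$. For a pure time derivative of order $j'$, we chain oscillations over the blocks $I''$ between $I$ and $I'$. The normalized oscillation on $I''$ enters with the coefficient
$$\frac{R''}{\bar R}\Big(\frac\theta{\theta''}\Big)^{j'}\lesssim\begin{cases}(d/d')^{(j'/3n-2/3)_+},&d'\le d,\\ (d/d')^{\min(j'/3n,\,2/3)},&d'\ge d.\end{cases}$$

If $d'\le d$, then $sd'/\bar R\approx d'/d$. The exponents add up to at most $M/3n-2/3=5/6$.

If $d'\ge d$, then $sd'/\bar R\lesssim(d'/d)^{1/3}$. The other factors gain $(d/d')^{2/3}$, because $\alpha$ is good.

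So every term decays like $\min(d/d',d'/d)^{1/6}$, up to powers of the number of intermediate blocks. This proves (c) for the far part.

Now let $|\alpha|=M$. At most one factor has order above $M/2$. We estimate it in $L^2$ and the others by (S1). The terms with no factor of order $M$ then have total norm $\lesssim N^*(I)$. The remaining term is the far part of $T_fW$ if $l=0$. If $l\ge1$, it is $\partial^\alpha F$ times a real function with bounded $\xi$-derivatives.

**The near part.** In this paragraph and the rest of the proof, $z=\xi-\xi'$ and $\Delta_zF=(F(\xi)-F(\xi-z))/z$. The near part of $\frac sd\Psi$ has the form
$$\int\mathsf m(\xi,z,\Delta_zF)\,dz.$$
On the central and outer blocks we undo the symmetrization, and $\mathsf m$ is uniformly smooth.

On a dyadic block $\Delta_zF\approx-1$. We add $\mathbf 1_{x'<x}$ to $K$. This adds $x$ to $\Psi$ and does not affect good derivatives. Then
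$$\mathsf m(\xi,z,\eta)=\frac s\pi\,\chi\cdot\Big[\arctan\frac1{s|\eta|h_1}+\arctan\frac1{sz|\eta|h_2}\Big], \tag{5}$$
where $h_1,h_2\approx1$ are uniformly smooth functions of $(\xi,z,\eta)$.

On every block, $\mathsf m$ and its $(\xi,\eta)$-derivatives are $O((s^{-1}+|z|)^{-1})$. The integral of this bound is $O(\log(2+s))$, which completes (c).

For $|\alpha|=M$, the derivative of the near part is $\mathcal T\partial^\alpha F+\mathrm{Rem}$, where $\mathcal Tw=\int\mathsf m_\eta\,\Delta_zw\,dz$ and
$$|\mathrm{Rem}|\lesssim\sum_{|\alpha'|<M}\int\frac{1+|\Delta_z\partial^{\alpha'}F|}{s^{-1}+|z|}\,dz .$$
Since $\|\Delta_zw\|\le\min(\|w_\xi\|,2|z|^{-1}\|w-c\|)$, we have both
$$\|\mathrm{Rem}\|_{\hat I}\lesssim\log(2+s)(1+P(I^*)),\qquad \|\mathrm{Rem}\|_{\hat I}\le\mu P(I^*)+C(\mu,s)N^*(I). \tag{6}$$

**Proof of (a).** Note that $\|sg\|_{L^2(I)}\approx\|\frac sd\theta^Mg\|_I$. Use the first bound in (6) when $d$ is so small that $\mathsf L\ll\mu\varpi$. Otherwise $s$ is bounded, and we use the second.

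**Proof of (b).** Let $w=\partial^\alpha F$ with $|\alpha|=M$ and $l\ge1$. Absorb the far multiplication term into $\mathcal T$. The equation gives
$$\tfrac sd\partial^\alpha\Psi=\tfrac{sR}\theta\,\partial^{(j+1,l-1)}F+O(\mathsf L). \tag{7}$$
Here $sR/\theta\lesssim1$. For $l=1$, the first term on the right has norm $\lesssim d^{1/4}\|\ell W\|_{L^2(I^*)}$. Also $\|w\|_{H^{-1}(I^*)}\lesssim N^*(I)$.

Suppose first that $s\ge s_0$, with $s_0$ large. The first term of (5) contributes an $L^2$-bounded operator to $\mathcal T$. The second contributes $\int\chi\,\mathsf p\,(w(\xi)-w(\xi'))\,d\xi'$, with the symmetric positive kernel
$$\mathsf p=\frac{sR}{2\pi}\,\frac{\sin(x+x')}{\cosh\delta-\cos(x+x')}\approx\frac1{s^{-2}+z^2}.$$
Pair $\mathcal Tw$ with $\tilde\chi^2w$, where $\tilde\chi\in C_c^\infty(\hat I)$ equals 1 on $I$. Symmetrizing and using Plancherel's theorem gives
$$\int\min(|k|,s)\,|\widehat{\tilde\chi w}(k)|^2dk\lesssim\big(\|\mathcal Tw\|_{\hat I}+P(I^*)\big)P(I^*).$$
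Splitting at $|k|=\log^2s$, we obtain
$$\|w\|_I^2\lesssim(\log s)^{-2}\big(\|\mathcal Tw\|_{\hat I}+P(I^*)\big)P(I^*)+(\log s)^4N^*(I)^2.$$
With (7) and the first bound in (6), this proves (b) once $s_0=s_0(\mu)$ is large.

If $s\le s_0$, then $\mathcal T=b_1-b_2H$ plus an operator with a $C^1$ kernel. Here $H$ is the Hilbert transform, $b_1,b_2$ are real and bounded in $C^3$, and $b_2\gtrsim1$. This operator is elliptic. So on nested intervals $I_1\Subset I_2\subset\hat I$,
$$\|w\|_{I_1}\le C(s_0)\big(\|\mathcal Tw\|_{I_2}+N^*(I)\big).$$
Apply this successively for $l=1,\dots,M$. Use (7), and the second bound in (6) with $\mu$ replaced by a much smaller number. This proves (b).

**Proof of (d).** Consider the near part, the terms containing $v(x)$, and the region $x'<x$. These contribute only when $x\gtrsim a^3$, where $s^2d\approx\ell$. By (4) and (5) they are $O(\mathsf L\,\ell^{4/5}d^{1-l}/s)$, which suffices.

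In the remaining terms, $l\ge2$ derivatives fall on $\partial_\delta K$ and gain a factor $R/R'$. These terms are bounded by
$$d^{1-l}R\int_{x'\gtrsim\ell^3}R'^{-2}\ell'^{4/5}\,dx'\lesssim s\,d^{2-l}\ell^{-1/5}.\qquad∎$$

## 4. Potential theory on a spike

**Lemma 3.** *Let $\Gamma_0(\zeta)=c_0(\zeta^3+A\zeta)+iY(\zeta)$, where $c_0>0$ and $Y=Y(0)-b\zeta^2+\cdots$ is even and real-analytic, with $b>0$. Take $r_0$ small and then $A\ge0$ small. Then $\Gamma_0$ maps $\{|\zeta|\le r_0,\ \operatorname{Im}\zeta>0\}$ strictly above the arc traced by real $\zeta$.*

*If $\Gamma$ coincides with this arc near its tip, and $w\,dx=Q(\zeta)\,d\zeta$ there with $Q$ holomorphic, then $\nabla\mathcal Sw$ extends harmonically from $D$ to a disc about the tip. The disc and the bounds are uniform in $A$.*

*Proof.* For small real $r$,
$$\Gamma_0(\zeta)-\Gamma_0(r)=(\zeta-r)\big[c_0(r^2+A)+(\zeta+r)(c_0\zeta-i\tilde b)\big], \tag{8}$$
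where $\tilde b=b+O(|\zeta|^2+r^2)$. The bracket vanishes only if $\zeta+r=c_0(r^2+A)/(i\tilde b-c_0\zeta)$, which forces $\operatorname{Im}\zeta\le0$. So the image of the half-disc misses the arc. It is connected and contains points above the tip.

For the second claim, push the contour in the Cauchy integral $(\partial_x-i\partial_y)\mathcal Sw$ onto the upper semicircle. There $|\Gamma_0(\zeta)-\Gamma_0(0)|\gtrsim r_0^2$. ∎

The next lemma is applied at a fixed time.

**Lemma 4.** *Let $a$ be small, and let $f$ be a spike of order 3 with*
$$|\partial_x^l\Psi|\lesssim s\,d^{2-l}\ell^{-1/4}\qquad(l=2,3). \tag{9}$$

*(a) On $\Gamma$ we have $|u|\lesssim1$, $|\nabla u|\lesssim\ell^{-1/4}$ and $|u_1|\lesssim|x|\ell^{-1/4}$.*

*(b) There are $A\approx a^2$ and $B\approx1$ such that $|f_x-B\,\mathsf C_A'|\lesssim s\,\ell^{3/4}$.*

*(c) Let $W$ be smooth, even and of mean zero. Put $\Phi=\mathcal SW$, $\mathcal D=\int_\Gamma|\nabla\Phi|^2dx$ and $\omega=1+|z-\gamma(0)|^{-1/8}$. Then*
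$$\|\ell W\|_{L^2}^2+\sum_Is^{-2}\inf_c\|W-c\|^2_{L^2(I)}\lesssim\mathcal D,\qquad\int_{\mathbb T\times\mathbb R}\omega^2|\nabla\Phi|^2\lesssim\|\ell W\|_{L^2}^2 .$$

*Proof of (a).* The function $\psi$ is bounded and harmonic in $D$, with boundary values $\Psi$. Away from the tip, the claim follows from Schauder estimates.

Fix a small constant $x_1$ and a point $(x_*,y_*)\in\Gamma$ with $0\le x_*\ll x_1$. Put $V=\Psi/x$. Since $\Psi$ is odd, (9) gives $|V'|\lesssim s\ell^{-1/4}$. Hence $V$ is bounded, and on $\Gamma$
$$|\psi-V_*x|\lesssim\ell_*^{-1/4}|x|\,(d_*+|x|+|y-y_*|).$$

Let $D_0=\{|x|<x_1,\ f(x_1)<y<f(x)\}$. If $C$ is large, (S2) gives $|y-y_*|\ge2|x|$ on $\partial D_0\cap\{|x|\ge Cd_*\}$. So the harmonic polynomial
$$\Pi=2C^2d_*^2+(y-y_*)^2-x^2$$
is $\gtrsim d_*^2+x^2+(y-y_*)^2$ on $\partial D_0$. The maximum principle gives $|\psi-V_*x|\lesssim\ell_*^{-1/4}\Pi$ in $D_0$.

Now rescale a disc of radius $cd_*$ about $(x_*,y_*)$ to unit size. There $\psi-V_*x$ is $O(\ell_*^{-1/4}d_*^2)$. By (9), its boundary values obey the same bound in $C^3$. Schauder estimates prove (a). On the central block we also use that $u_1$ is odd.

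*Proof of (b).* Let $Z=X+iY$ map the upper half-plane conformally onto the region above $\Gamma$, with $Z(\zeta+2\pi)=Z(\zeta)+2\pi$ and $Z(0)=\gamma(0)$. Let $\rho\in[-\pi,\pi]$ be the boundary variable and put $\bar\rho=a^2+|\rho|$. We first show
$$|Z_\rho|\approx\bar\rho\approx\sqrt R,\qquad X_\rho\approx\ell^2\approx a^2+\rho^2,\qquad|Z_{\rho\rho}|\lesssim1. \tag{10}$$

Consider $\mathfrak g=\operatorname{Im}Z^{-1}$. It is positive and harmonic above $\Gamma$, vanishes on $\Gamma$, and equals $y+O(1)$. Since $D$ contains the vertical ray below the tip, comparison with a slit disc gives $\mathfrak g\lesssim|z-\gamma(0)|^{1/2}$.

For large $C$, (S2) shows that near the tip $D$ lies below the arc
$$\Gamma_0(\zeta)=\gamma(0)+iCa^4+C(\zeta^3+a^2\zeta)-i\zeta^2.$$
By Lemma 3, $\mathfrak g\circ\Gamma_0$ is positive and harmonic on a fixed half-disc. By Harnack's inequality it is $\gtrsim1$ at a fixed interior point, so it is $\gtrsim\operatorname{Im}\zeta$ near $0$. Thus $\mathfrak g(\gamma(0)+iy)\gtrsim\sqrt y$ for $2Ca^4\le y\le c$.

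Seen from above, $\Gamma$ is uniformly $C^3$ at scale $R$. Harnack's inequality, Hopf's lemma and Schauder estimates therefore give $|\nabla\mathfrak g|\approx R^{-1/2}$ and $|\nabla^2\mathfrak g|\lesssim R^{-3/2}$ on $\Gamma$. This proves (10).

Let $\tilde p$ be $p$ minus its first-order Taylor polynomial at the tip, computed from $D$. By symmetry that polynomial depends only on $y$. Put
$$g_1=\partial_\rho(\tilde p\circ Z),\qquad g_2=|Z_\rho|\,\partial_n\tilde p,$$
where $\partial_n$ is the upward normal derivative. Then $g_1$ is odd and $g_2$ is even. By (a) and (10), $|g_i|+\bar\rho|g_i'|\lesssim\bar\rho^{11/4}$.

In the upper half-plane, $\tilde p\circ Z$ is the Poisson integral of its boundary values plus a multiple of $\operatorname{Im}\zeta$. The jump relation for $p=\mathcal S1$ and the identity $Y_\rho=HX_\rho$ give
$$2X_\rho=\text{const}-Hg_1-g_2,\qquad2Y_\rho=g_1-Hg_2 .$$
In the region $|\rho'|\ge a^2$, subtract from the kernel of $H$ its second-order Taylor polynomial in $\rho$. This shows that $Hg_i$ is a polynomial of degree at most 2, with bounded coefficients, plus $O(\bar\rho^{11/4})$. By parity,
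$$X_\rho=A_1+3B_1\rho^2+O(\bar\rho^{11/4}),\qquad Y_\rho=-2B_2\rho+O(\bar\rho^{11/4}). \tag{11}$$
Comparing with (10) and (S2), we find $A_1\approx a^2$ and $B_1,B_2\approx1$.

Set $r=B_1^{1/3}\rho$, $A=A_1B_1^{-1/3}$ and $B=B_2B_1^{-2/3}$. Then $X=(r^3+Ar)(1+O(\ell^{3/4}))$. Since $f_x=Y_\rho/X_\rho$, (b) follows.

*Proof of (c).* In this proof, norms of functions of $\rho$ are in $L^2(d\rho)$. Let $g=\partial_\rho(\Phi\circ Z)$. The jump relation gives
$$2WX_\rho=-Hg-|Z_\rho|\,\partial_n\Phi .$$
The part $W_2$ of $W$ coming from the last term satisfies $\|W_2/s\|_{L^2}^2\lesssim\mathcal D$, which suffices for that part.

By (10), $\|(1+a/\bar\rho)g\|^2\lesssim\mathcal D$. Since $H$ is bounded, $\|\ell W\|_{L^2}^2\lesssim\mathcal D$. This also handles the blocks with $d\gtrsim a^3$, where $s^{-1}\approx\ell$.

For the other blocks, write $g=(e^{i\rho}-1-a^2)\tilde g$. The commutator $[H,e^{i\rho}]$ has range in $\operatorname{span}(1,e^{i\rho})$. Hence $Hg=c+g_3$ with $\|ag_3/\bar\rho\|^2\lesssim\mathcal D$. Integrating over $|\rho|\le a$ then gives $ac^2\lesssim\mathcal D$.

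The contribution of $g_3/X_\rho$ to our sum is $\lesssim\|ag_3/\bar\rho\|^2$. By (11), $c/X_\rho$ oscillates on a block by $O(|c|a^{-2}(d/a^3)^2)$. Its contribution is
$$\lesssim\sum_{d\lesssim a^3}c^2a^{-8}d^3\lesssim ac^2.$$

For the last inequality of (c), note that $\ell^{-2}dx$ is comparable to $R^{-1/2}$ times arclength. It gives mass $O(\sqrt\lambda)$ to any disc of radius $\lambda$. So for bounded $y$, Cauchy–Schwarz gives
$$|\nabla\Phi(z)|^2\lesssim\int\frac{\ell^{-2}dx}{|z-\gamma|^{1/3}}\int\frac{\ell^2W^2dx}{|z-\gamma|^{5/3}}\lesssim\int\frac{\ell^2W^2dx}{|z-\gamma|^{5/3}},$$
with distances taken on the cylinder. Integrate against $\omega^2$, using $\frac53+\frac14<2$. For large $|y|$, $\nabla\Phi$ decays exponentially because $W$ has mean zero. ∎

## 5. Approximate solutions

Let $\mathcal O=\{q\in\mathbb R^N:\sum_{j=0}^{N-1}|q_j|<\frac12\}$. We may assume that $f_*$ has mean zero.

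**Proposition 5.** *For small $\varepsilon$ there is a smooth family of even, mean-zero functions $f^a(x,t;q)$, defined for $q\in\overline{\mathcal O}$ and $\varepsilon\le\tau\le3\varepsilon$, with the following properties.*

*(i) $f^a$ is a spike of order $M$. As $\varepsilon\to0$, it tends to $f_*$ smoothly away from $0$.*

*(ii) $|f^a_x-B^a\mathsf C'_{A^a}|\lesssim s\ell^{3/4}$, where $A^a=\sqrt{\phi^a/B^a}$. Here $B^a,\phi^a$ are polynomials in $(\tau,\varepsilon)$ with bounded coefficients, $B^a=1+O(\varepsilon)$, and*
$$\phi^a=\varepsilon^4\tau^N+\sum_{j<N}q_j\,\varepsilon^{N+4-j}\tau^j+(\text{terms of total degree}>N+4). \tag{12}$$

*(iii) The error $E=\int_0^xf^a_t-\Psi[f^a]$ satisfies the bounds (9). For good $(j,l)$ and $i\le j$,*
$$|\partial_t^i\partial_x^lE|\lesssim\mathsf L\,\varepsilon^{j-i}\,\theta^{-j}d^{1-l}/s. \tag{13}$$

*Proof.* We build a formal power series solution at the cusp and glue a cubic into its tip.

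**Step 1: function classes.** Let $r=x^{1/3}$. Let $\chi_0$ be an even cutoff supported in $|x|<x_0$ and equal to 1 for $|x|\le x_0/2$. Put
$$e_0=\chi_0r^{-2},\qquad e_k=\chi_0r^{-2}\operatorname{Re}\big[(ir)^k\log(-ir)\big]\quad(k\ge1).$$
We classify even functions that are smooth away from 0 by their form for small $r>0$.

- $\mathcal R$ consists of analytic functions of $r^2$.
- $\mathcal P^m$ consists of $r^m$ times polynomials in $\log r$ with coefficients analytic in $r$.
- $\mathcal A_k$ consists of elements of $\mathcal R$ plus convergent series $\sum_{j\ge k}c_je_j$. We set $\mathcal A_k=\mathcal A_0$ for $k<0$.

Each class is preserved by multiplication by $\mathcal R$ and by $v\mapsto\partial_x(xv)$.

Take a background $f^0=c-br^2+\cdots\in\mathcal R$ with $b>0$. Near the tip its graph is $\Gamma_0(r)=r^3+if^0$. Write $\mathcal S_mv=\partial_y^m\partial_x\mathcal Sv|_\Gamma$ and $L=\partial_xT_{f^0}$.

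By Lemma 3 and parity, $\mathcal S_mv\in x\mathcal R$ near 0 for $v\in\mathcal R+\mathbb Re_0$. In the same way $\Psi[f^0]\in x\mathcal R$. We claim that for $m'\ge-2$ and $k\ge1$,
$$\mathcal S_m\mathcal P^{m'}\subset x(\mathcal R+\mathcal P^{m'-1-2m}),\qquad L\mathcal A_k\subset\mathcal A_{k-1},\qquad Le_k\in\frac{\beta_k}{2b^2}e_{k-1}+\mathcal A_k, \tag{14}$$
where $\beta_1=1$ and $\beta_k=k(k-1)$ for $k\ge2$. Together with the preceding remark, this also gives $L\mathcal A_0\subset\mathcal A_0$.

For $v\in\mathcal P^{m'}$ we can write $3r^2v=\operatorname{Re}Q(r)=\frac12(Q(r)+Q(-r))$. Here $Q$ is a polynomial in $\log(-i\zeta)$ whose coefficients are holomorphic, real on the imaginary axis, and $O(\zeta^{m'+2})$.

In the Cauchy integral, push the contour up for $Q(r)$ and down for $Q(-r)$. For $z\in D$ near the tip, both small roots $\zeta_1,\zeta_2$ of $\Gamma_0(\zeta)=z$ lie in the lower half-plane, by Lemma 3. Hence
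$$(\partial_x-i\partial_y)\mathcal Sv=U_0(-\zeta_1)+U_0(-\zeta_2)+\text{(a function holomorphic near the tip)},$$
where $U_0(\zeta)=iQ(\zeta)/\Gamma_0'(-\zeta)$. Applying $\partial_y$ replaces $U_m$ by $U_{m+1}=-iU_m'/\Gamma_0'(-\zeta)$, which lowers the order by two.

On $\Gamma$, (8) shows that the roots are $r$ and $-\sigma(r)$, with $\sigma(r)=r+ir^2/b+O(r^3)$. Since $U_m(-\bar\zeta)=-\overline{U_m(\zeta)}$,
$$\mathcal S_mv\in\operatorname{Re}\big[U_m(\sigma(r))-U_m(r)\big]+x\mathcal R .$$
The difference gains one order. This proves the first inclusion in (14).

If $Q=(i\zeta)^k(1+O(\zeta))\log(-i\zeta)$, the difference again contains only a single logarithm. Its leading part is
$$\frac{ir^2}{2b^2}\Big(\frac Qr\Big)'\sim\frac i{2b^2}(ir)^k\big[(k-1)\log(-ir)+1\big].$$
Differentiating and using (3) proves the rest of (14).

These formulas are analytic in any parameters on which $f^0$ depends polynomially. So the inclusions also hold for derivatives of the operators with respect to those parameters.

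**Step 2: the formal solution.** For $0\le k\le M$ let
$$\mathcal V_k=\mathcal A_{N+4-k}+\mathcal P^{6n-k}.$$
Consider $f^{o}=f_*+\sum_{k=1}^Mf_k$, where $f_k$ is a homogeneous polynomial of degree $k$ in $(t,\varepsilon)$ with coefficients in $\mathcal V_k$. For $k\le N+4$, let $\pi_k$ be the coefficient of $e_{N+4-k}$ in $f_k$.

Let $\mathcal N_k$ be the degree-$k$ term in the formal expansion of $\partial_x\Psi[f^o]$, for $k<M$. We claim that it has coefficients in $\mathcal V_{k+1}$. For $k<N+4$, we also claim that its $e_{N+3-k}$-coefficient is $\frac12\beta_{N+4-k}\pi_k$.

Split $f^o=f^0+w$, where $f^0$ has coefficients in $\mathcal R$ and the degree-$k$ part of $w$ has coefficients in $\mathcal P^{(N+4-k)_+-2}$. Step 1 handles the terms of order zero and one in $w$, and gives the stated coefficient.

The terms of order $m\ge2$ are multiples of $\partial_x[w^j\mathcal S_{m-1}(w^{m-j})]$, with $0\le j\le m$. The $x\mathcal R$ part of $\mathcal S_{m-1}$ with $j\le1$ contributes to $\mathcal V_k$. By (14), every other contribution lies in $\mathcal P^{mN-k}\subset\mathcal V_k$. Elements of $\mathcal V_k$ do not affect the stated coefficient, so the claim follows. All terms of $\Psi[f^o]$ lie in $x\mathcal P^{-2}$, and thus vanish at $x=0$.

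We can therefore define the $f_k$ recursively by $\partial_tf_{k+1}=\mathcal N_k$, with
$$f^o|_{t=0}=f_*+\sum_{j=0}^Nc_j\,q_j\,\varepsilon^{N+4-j}e_j,\qquad q_N=1 .$$
Then $\int_0^xf^o_t=\Psi[f^o]$ formally, in all degrees below $M$.

Since $\partial_t\pi_{k+1}=\frac12\beta_{N+4-k}\pi_k$, the $e_0$-coefficient of $f^o$ starts in degree $N+4$. In that degree it is a sum of nonzero multiples of $c_jq_j\varepsilon^{N+4-j}t^j$. Call this coefficient $-\phi^a/9$, and choose the $c_j$ so that (12) holds.

**Step 3: gluing.** Collect the constant and $r^2$ terms of $f^0$, and write
$$f^o=c-B^ar^2-\tfrac19\phi^ar^{-2}+v\qquad(|x|\le x_0).$$
The degree-$k$ part of $v$ has coefficients in $\mathcal P^{m_k}$, where $m_k=\min(4,\max(N+4-k,1)-2)$. These exponents satisfy $m_k+\frac k{n+1}\ge3-\frac1{n+1}$. For $r\ge a$ we have $\varepsilon\le r^{1/(n+1)}$. Consequently,
$$|\partial_{t,\varepsilon}^j(x\partial_x)^lv|\lesssim r^{14/5-j/n}\qquad(r\ge a). \tag{15}$$
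Also $v\to0$ smoothly away from 0 as $\varepsilon\to0$.

Let $\chi$ be an even cutoff equal to 1 on $[-1,1]$, and define
$$\tilde v=\chi_0\,(1-\chi(x/a^3))\,v,\qquad f^a=\chi_0\,(c+B^a\mathsf C_{A^a})+\tilde v+(1-\chi_0)f^o .$$
We have $\phi^a\approx a^4$. By Lemma 1 and (15), $f^a$ satisfies (ii), (S2), and (S1) for $j\le M+1$ and each $l$. The same proof gives (S1) with $\partial_{t,\varepsilon}$ in place of $\partial_t$. Integrating in $x$,
$$|\partial^j_{t,\varepsilon}f^a|\lesssim\ell^{2-j/n}\qquad(j=M,\,M+1). \tag{16}$$

The function $f^a-\tilde v$ is an exact cubic near 0. By Lemma 3, its flux there is $x$ times a uniformly analytic function of $(x^2,y)$, so it satisfies (9). The difference of the fluxes is
$$\Psi[f^a]-\Psi[f^a-\tilde v]=\int_0^1T_{f^a-\lambda\tilde v}\,\tilde v\,d\lambda,$$
which satisfies (9) by Lemma 2(d). Finally, $\int_0^xf^a_t$ satisfies (9) because $\theta^{-1}\lesssim\ell^{-1/4}$. Hence $E$ satisfies (9).

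**Step 4: proof of (13).** Apply Lemma 2(c) with the two parameters $(t,\varepsilon)$. Together with (S1), (16) and $sR\lesssim\theta$, it gives
$$|\partial_{t,\varepsilon}^j\partial_x^lE|\lesssim\mathsf L\,\theta^{-j}d^{1-l}/s\qquad\text{for good }(j,l). \tag{17}$$

Fix $x\ne0$ and let $(t,\varepsilon)\to0$ along a ray. By (2), the derivatives of $f^a-f^o$ of order at most $M$ tend to zero away from the origin. The differentiated integrands defining $E$ are $O(|x'|^{-6/7})$ near $x'=0$, by (16) and the far estimate in Lemma 2. By dominated convergence and Step 2, all $(t,\varepsilon)$-derivatives of $\partial_x^lE$ of order below $M$ tend to zero.

For $|x|\ge\varepsilon^{3n}$ the weights are comparable along the ray. So Taylor's formula and (17) give (13) there.

For $|x|\le\varepsilon^{3n}$ we have $\theta\lesssim\varepsilon$, so (17) implies (13) when $l\ge2$. For $l=1$, and then $l=0$, integrate inward from $|x|=\varepsilon^{3n}$. This is allowed because $j\ge M-1$, so the right side of (13) decays like a negative power of $d$.

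Finally, subtract from $f^a$ its mean. This replaces $E$ by the periodic function $E-xE(\pi)/\pi$ and preserves all the bounds. ∎

## 6. The energy estimate

Let $\chi_1$ be smooth, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$. Put $\tilde E=\chi_1(\tau/\varepsilon)E$. We solve
$$f_t=\partial_x\big(\Psi[f]+\tilde E\big),\qquad f(\cdot,-3\varepsilon)=f^a(\cdot,-3\varepsilon;q). \tag{18}$$
Then $f=f^a$ for $\tau\ge2\varepsilon$, and **$f$ solves the unforced equation (1) for $\tau\le\varepsilon$**. By (13), $\frac sd|\partial^\alpha\tilde E|\lesssim\mathsf L$ for $|\alpha|=M$.

We use the standard local theory [8], which is unaffected by a smooth source. The solution is smooth, unique and continuous in $q$ in every $C^k$ norm. It continues, with all derivatives bounded, as long as its $C^4$ norm is bounded. It is even and has mean zero.

Let $C_1$ be a large constant, fixed below before $\varepsilon$. Put
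$$\mathcal Y(t)=\sum_I\theta^{-\kappa}\big(1+N_{M-1}(I)\big)^2.$$
Call $(q,t_*)\in\mathcal O\times[-2\varepsilon,0)$ *admissible* if the following hold on $[-3\varepsilon,t_*]$:

- the solution exists;
- it is a spike of order $M/2$ with a constant less than $C_1$;
- $\int\mathcal Y\,dt<1$.

Admissibility is an open condition. Since $\sum_I\theta^{-\kappa}\lesssim\tau^{-2\kappa}$, every pair $(q,-2\varepsilon)$ is admissible. For an admissible pair, (18) and Proposition 5(iii) imply (9). So Lemma 4 applies at each time.

**Proposition 6.** *For an admissible pair, $W=\partial_t^Mf$ satisfies*
$$\int_{-3\varepsilon}^{t_*}\Big(\|\ell W\|_{L^2}^2+\sum_IN_M(I)^2\Big)dt\lesssim\log(1/\varepsilon).$$

*Proof.* Multiply Lemma 2(b) by $\varpi$, square, and sum over the blocks. Taking $\mu$ small, we get
$$\sum_I\varpi^2P(I)^2\lesssim\|\ell W\|_{L^2}^2+\mathcal Y. \tag{19}$$
Let $\Phi=\mathcal SW$. By (3),
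$$W_t+(u_1W)_x=\partial_x(-\Phi_x\circ\gamma+g),\qquad g=\partial_t^M(\Psi+\tilde E)-T_fW .$$
By Lemma 2(a) and (19), for every $\mu>0$,
$$\|sg\|_{L^2}^2\le\mu\|\ell W\|_{L^2}^2+C_\mu\mathcal Y. \tag{20}$$

The curve $\Gamma$ moves with velocity $V=u+(0,\tilde E_x)$. By Lemma 4(a), parity, and the bound $\ell^{-1/4}\lesssim R^{-1/8}$, the function $V$ is uniformly Lipschitz on $\Gamma$ for the metric $\omega|dz|$ of the cylinder. McShane's theorem extends it to the cylinder with $|\nabla V|\lesssim\omega$.

Our energy is
$$\mathcal H=\int_{\mathbb T\times\mathbb R}|\nabla\Phi|^2=-2\iint G(\gamma(x)-\gamma(x'))\,W(x)W(x')\,dx\,dx'.$$
Differentiating along $V$ gives
$$\mathcal H'=-4\int W\,V\cdot(\nabla\Phi)_{av}\,dx+4\int_\Gamma(g-\Phi_x)\,d\Phi,$$
where $(\nabla\Phi)_{av}$ is the average of the two traces.

Apply the divergence theorem on both sides of $\Gamma$ to the tensor $\nabla\Phi\otimes\nabla\Phi-\frac12|\nabla\Phi|^2\mathrm{Id}$, tested against $V$. It bounds the first term by $C\int\omega|\nabla\Phi|^2$. By Lemma 4(c), this is at most $\mu\mathcal D+C_\mu\mathcal H$.

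Next, $(\Phi_x-i\Phi_y)^2$ is holomorphic in $D$ and decays at infinity, so its integral over $\Gamma$ vanishes. Taking real parts gives the Rellich identity
$$\int_\Gamma\Phi_x\,d\Phi=\frac12\int_\Gamma|\nabla\Phi|^2dx=\frac12\mathcal D .$$
This term has the good sign because the heavy fluid lies below the graph.

Finally, $|\int g\,d\Phi|\lesssim\|sg\|_{L^2}\mathcal D^{1/2}$. With (20) and Lemma 4(c), we obtain
$$\mathcal H'+\mathcal D\le C\mathcal H+C\mathcal Y.$$
At $t=-3\varepsilon$, Lemma 4(c) and (16) give $\mathcal H\lesssim\int\ell^{-3}dx\lesssim\log(1/\varepsilon)$. Hence $\int\mathcal D\,dt\lesssim\log(1/\varepsilon)$.

Since $\inf_c\|(\theta\partial_t)^MF-c\|_I\approx s^{-1}\inf_c\|W-c\|_{L^2(I)}$, Lemma 4(c) and (19) finish the proof. ∎

## 7. Proof of the theorem

### 7.1. The parameters of the cubic are almost polynomials

Fix an admissible pair and write $\tau_*=-t_*$. Take $A(t),B(t)$ from Lemma 4(b) and put $\phi=BA^2$. For $\tau\ge2\varepsilon$ we take them to be $A^a,B^a$.

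Choose $\eta_1,\eta_2\in C_c^\infty(1,2)$ of mean zero and dual to the pair $-x^{2/3},\,-\frac19x^{-2/3}$. Define
$$B_\lambda(t)=\lambda^{-2}\!\int f(\lambda^3x,t)\,\eta_1\,dx,\qquad\phi_\lambda(t)=\lambda^2\!\int f(\lambda^3x,t)\,\eta_2\,dx .$$
Given $\tau_0\in[\tau_*,2\varepsilon]$, take $\lambda=\tau_0^{8n/9}$. For $\tau_0\le\tau\le\frac32\tau_0$, Lemma 4(b) and (2) give
$$|B_\lambda-B|+\lambda^{-4}|\phi_\lambda-\phi|\lesssim\lambda^{3/4}+(a/\lambda)^6\lesssim\tau_0^{2n/3}.$$
Cauchy–Schwarz gives
$$|\partial_t^MB_\lambda|+\lambda^{-4}|\partial_t^M\phi_\lambda|\lesssim\lambda^{-9/2}\|\ell W\|_{L^2}.$$

Let $B^{\tau_0},\phi^{\tau_0}$ be the Taylor polynomials of degree $M-1$ of $B_\lambda,\phi_\lambda$ at $\tau_0$. By Proposition 6, the Taylor remainders are $O(\tau_0^{n/2-1})$ and $O(\lambda^4\tau_0^{n/2-1})$ respectively. The key point is that
$$\lambda^4\tau_0^{n/2}=\tau_0^{N+n/18}\ll a^4.$$
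Fix a non-integer $\nu\in[\frac n{20},\frac n{20}+1]$. For large $n$ we obtain
$$|B-B^{\tau_0}|\lesssim\tau_0^\nu,\qquad|\phi-\phi^{\tau_0}|\lesssim\tau_0^{N+\nu}\qquad(\tau_0\le\tau\le\tfrac32\tau_0).$$

Compare these estimates on overlapping intervals. When $\tau_0$ changes by a factor of at most $5/4$, the $\tau^j$-coefficient of $\phi^{\tau_0}$ changes by $O(\tau_0^{N+\nu-j})$. At $\tau_0=2\varepsilon$ it is within $O(\varepsilon^{N+\nu-j})$ of the corresponding coefficient of $\phi^a$. The same holds for $B$, with $\nu$ in place of $N+\nu$.

Let $\tilde\phi$ be the part of $\phi^{\tau_*}$ of degree less than $N+\nu$ in $\tau$. Let $\tilde B$ be the part of $B^{\tau_*}$ of degree less than $\nu$. We sum the geometric series, from $\tau_*$ for the low coefficients and from $2\varepsilon$ for the high ones. This gives
$$|\phi-\tilde\phi|\lesssim\tau^{N+\nu},\qquad|B-\tilde B|\lesssim\tau^\nu\qquad(\tau_*\le\tau\le3\varepsilon). \tag{21}$$
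It also shows that the retained coefficients satisfy
$$|\tilde\phi_j-\phi^a_j|\lesssim\varepsilon^{N+\nu-j},\qquad|\tilde B_j-B_j^a|\lesssim\varepsilon^{\nu-j}. \tag{22}$$

Define the shooting map
$$J(q,t_*)=\big(\varepsilon^{j-N-4}\tilde\phi_j\big)_{0\le j<N}.$$
It is continuous on the admissible set. By (12) and (22),
$$J(q,t_*)=q+O(\varepsilon). \tag{23}$$

### 7.2. The bounds improve at a zero of $J$

**Proposition 7.** *For a suitable $C_1$ and all small $\varepsilon$, the following holds. If $(q,t_*)$ is admissible and $J(q,t_*)=0$, then $f$ is a spike of order $M/2$ with constant $C_1/2$, and $\int\mathcal Y\,dt\le\frac12$.*

*Proof.* Cover the space-time region, with bounded overlap, by rectangles of the form (block) × (time interval of length $\approx\min(\theta,\varepsilon)$). The weights are comparable to constants on each rectangle. Use the coordinates $(\xi,t/\theta)$, and put $h=\min(\theta,\varepsilon)^\kappa$.

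On each rectangle we choose a reference function $f^{r}$. Let $\mathcal W$ be $(f-f^r)/R$ minus its spatial mean.

*Case $\theta\ge\varepsilon^{1-\kappa}$.* Let $f^r$ be the Taylor polynomial in time of $f^a$ at $t=-3\varepsilon$, of degree $M-1$. The time side of the rectangle has length $O(h)$, so
$$\|\mathcal W\|_{L^2}\lesssim h^M\|\mathcal W\|_{H^M}.$$
We may extend $\mathcal W$ by zero to earlier times, and it remains in $H^M$.

*Case $\theta<\varepsilon^{1-\kappa}$.* Since $J=0$, (12) and (22) show that $\tilde\phi=\varepsilon^4\tau^N(1+o(1))$ as $\varepsilon\to0$. They also show that $\tilde B,\tilde\phi$ satisfy the hypotheses of Lemma 1. Let $f^r=\tilde B\,\mathsf C_{\tilde A}$, with $\tilde A=(\tilde\phi/\tilde B)^{1/2}$.

Use Lemma 4(b), (21) and $a\gtrsim\tau^{n+1}$. For large $n$,
$$|f_x-f^r_x|/s\lesssim\ell^{3/4}+\tau^{\nu-4}\lesssim\ell^{1/21}\lesssim h^M. \tag{24}$$
The last step holds because $h\ge\theta^{2\kappa}$, so $h^M\ge d^{3\kappa}\gtrsim\ell^{12\kappa}$. In this case the time side has length $\gtrsim h$.

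In both cases $f^r$ satisfies (S2), and (S1) to order $M$, on the rectangle. For small $\varepsilon$ it does so with a constant $C_0$ *independent of $C_1$*. Indeed, $C_1$ enters only through the errors in (22), which are negligible as $\varepsilon\to0$. Enlarge $C_0$ so that it is also a spike constant for $f^a$, and fix $C_1=4C_0$.

In both cases we also have
$$\Theta^2:=\|\mathcal W\|_{H^M}^2+h^{-2M}\|\mathcal W\|_{L^2}^2\lesssim\theta^{-1}\int\Big(1+\sum N_M(I)^2\Big)dt.$$
The integral is over the time side, and the sum is over the boundedly many blocks meeting the rectangle. By Proposition 6, $\Theta\lesssim h^{-1/\kappa}$.

The Sobolev inequalities on squares of side $\approx h$ now give, for large $n$,
$$\|\mathcal W\|_{H^{M-1}}\lesssim h\Theta,\qquad\max_{|\alpha|\le M/2+1}|\partial^\alpha\mathcal W|\lesssim h^{M/2-2}\Theta\lesssim h. \tag{25}$$
Since $h\le\varepsilon^\kappa$, the second bound improves the spike constant to $2C_0$. The first bound, together with $h^2\le(\theta\varepsilon)^\kappa$, gives
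$$\int\mathcal Y\,dt\lesssim\int\sum_I\theta^{-\kappa}\big(1+h^2N_M(I)^2\big)dt\lesssim\varepsilon^{1-2\kappa}+\varepsilon^\kappa\log(1/\varepsilon).$$
This is at most $\frac12$ for small $\varepsilon$. ∎

### 7.3. Conclusion

Fix a small $\varepsilon$ and any $t_1\in(-2\varepsilon,0)$. The admissible zeros of $J$ with $t_*\le t_1$ form a compact set. Indeed, they satisfy $q=O(\varepsilon)$ by (23), and they obey the improved bounds of Proposition 7. By the local theory, these bounds pass to limits, so every limit is again an admissible zero.

By homotopy invariance, the Brouwer degree of $J(\cdot,t_*)$ at $0$ on the admissible slice is independent of $t_*$. At $t_*=-2\varepsilon$ the slice is $\mathcal O$, and the degree is 1 by (23). So there is an admissible zero for every $t_*\in[-2\varepsilon,0)$.

Let $t_*\to0$ along a sequence for which $q$ and the coefficients of $\tilde B,\tilde\phi$ converge. The limiting solution of (18) exists on $[-3\varepsilon,0)$. It is a spike of order $M/2$, and it satisfies (24) and the pointwise bound in (25). It solves (1) on $[-\varepsilon,0)$. Put
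$$T=\varepsilon,\qquad b=\tilde B(0),\qquad\beta=(\tilde\phi_N/b)^{1/2}>0.$$
Then $\tau^{-2n}\tilde A\to\beta$ as $t\to0$.

*Part 1.* The slope bound follows from $s\lesssim\ell^{-1}$. The velocity is bounded on $\Gamma$ by Lemma 4(a), and it jumps across $\Gamma$ by at most 2. The maximum principle bounds it everywhere.

*Part 2.* Away from $x=0$, (S1) bounds the time derivatives, which gives convergence in $C^n$. The bound $|f_x|\lesssim|x|^{-1/3}$ then gives uniform convergence. Letting $t\to0$ in (24), we find for small $x>0$
$$f_x(x,0)=-\tfrac23b\,x^{-1/3}\big(1+O(x^{1/63})\big).$$

*Part 3.* The profile follows from (24) and the scaling of $\mathsf C_A$. On the central block $h\to0$ as $t\to0$. So (25) gives $f_{xx}(0,t)=-2\tilde B/\tilde A^2+o(a^{-4})$, which is the stated rate.

Finally, as $\varepsilon\to0$, (25) and Proposition 5(i) show that $f_x\to f_*'$ away from 0, uniformly in $t$. Since $|f_x|\lesssim|x|^{-1/3}\in L^2$, the convergence holds in $L^\infty_tH^1_x$. ∎
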